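# The Kotzig chain mixes rapidly on every Eulerian graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kotzig chain walks on the Euler tours of an undirected graph by reversing the segment between two visits to a vertex. Whether it mixes rapidly has been open since the work of Tetali and Vempala, even for 4-regular graphs. We prove that on every Eulerian multigraph with $m$ edges and more than one tour, its relaxation time lies between $m/2$ and $m$, and its mixing time is $O(m^{3/2}\log m)$. This gives a $\widetilde O(m^{3/2})$-time sampler for undirected Euler tours. The proof views a reversal as a re-pairing of half-edges and compares it with a second re-pairing, which cuts the tour into two circuits.

## 1. Introduction

Let $G$ be a connected multigraph with $m$ edges and all degrees even. Loops are allowed. Write $\deg v=2d_v$, and let $\Delta$ be the maximum degree. Let $\Omega$ be the set of Euler tours up to rotation and reversal, with the two ends of a loop distinguished. We assume $\Delta\ge4$, since otherwise $|\Omega|=1$.

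One step of the lazy **Kotzig chain** is as follows.

1. Choose uniformly one of the $m$ vertex visits of the tour.
2. Choose uniformly another visit to the same vertex. If there is none, do nothing.
3. With probability $1/2$, reverse the segment between the two visits.

The transition matrix $P$ is symmetric. By a theorem of Kotzig [Ko, AK], any two Euler tours are connected by such reversals. (Subdividing edges reduces this statement to simple graphs.) So the chain converges to the uniform measure $\mu$ on $\Omega$.

### Previous results

Tetali and Vempala [TV] introduced the chain and claimed rapid mixing for $\Delta\le6$. That proof has not been accepted: Chebolu, Cryan and Martin [CCM] report that "no correct proof of rapid mixing has yet been found for any class of Eulerian graphs". I know of no later polynomial bound, even for 4-regular graphs.

Counting Euler tours exactly is #P-complete [BW]. There were two algorithmic advances in 2026.

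- Anari [An] gave a $\widetilde O(m^{3/2})$-time sampler for *directed* Euler tours. It uses a different chain and a determinantal representation of directed tours.
- Chen and Liu [CL, Corollary C.8] gave a fully polynomial randomized approximation scheme (FPRAS) for counting undirected tours. They combine a reduction of Ge and Štefankovič [GS] with an FPRAS for common bases of two matroids (see also [OA]). Their matroid algorithm works on a relaxed state space and has the unoptimized running time $\widetilde O(N^{13}/\varepsilon^2)$ on $N$ elements.

### New results

**Theorem 1.** The spectral gap of the Kotzig chain satisfies
$$\frac1m\le \operatorname{gap}(P)\le\frac{\Delta}{\Delta-2}\cdot\frac1m .$$

The lower bound is attained by two vertices joined by four parallel edges.

**Theorem 2.** From every starting tour, the chain is within total variation distance $\varepsilon$ of $\mu$ after
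$$O\!\left(m^{3/2}\sqrt{\log m\,\log\Delta}+m\log(1/\varepsilon)\right)$$
steps. The implied constant is absolute.

**Corollary 3.** An Euler tour can be sampled with total variation error $\varepsilon$ in time $O(m^{3/2}\log^2m+m\log m\log(1/\varepsilon))$. The number of tours can be estimated within a factor $1\pm\varepsilon$, with probability at least $3/4$, in time $\widetilde O(m^3/\varepsilon^2)$.

Theorems 1 and 2 settle the rapid mixing question for all Eulerian graphs. In Corollary 3 the running times are new, and the sampler matches the exponent in [An] for directed graphs.

### Method and credit

A reversal can be described as a partial duality in the sense of Chmutov and Vignes-Tourneret [CV], as explained in Section 2.

Bounding a gap by expanding the square of the generator is the discrete Bochner method [BCDP, Ca], used recently in [FQW, CL]. For Euler tours the resulting local terms can be negative. The main new step is to subtract a second sum of squares, indexed by decompositions of $G$ into two circuits. After this subtraction every local contribution is nonnegative.

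For Theorem 2 we deduce a spectral independence bound in the sense of [ALO]. We then use a continuous form of the local-to-global argument of [KO, AL] to obtain a Nash-type inequality, as in [DS].

## 2. Tours and their partial duals

Let $H$ be the set of half-edges. Let $\alpha$ be the perfect matching of $H$ that joins the two halves of each edge.

A *transition* is a pair of half-edges at a common vertex. A *system* $S$ is a partition of $H$ into transitions. Its *circuits* are the alternating cycles of $\alpha\cup S$. Tours are exactly the systems with one circuit. Orienting a circuit makes one half-edge of each of its transitions an *arrival* and the other a *departure*.

A *site* of $S$ is the union $Q$ of two transitions of $S$ at the same vertex $v$. Put
$$c_Q=\frac1{d_v-1}.$$
To *re-pair* $Q$ is to replace its pairing by one of the other two pairings of this four-element set.

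In [CV, §§2.3–2.4], a hypermap is a triple of coloured perfect matchings, and partial duality exchanges two colours along chosen bicoloured cycles. If $S'$ is obtained from $S$ by re-pairing $Q$, then $Q$ is a bicoloured 4-cycle of the hypermap $(\alpha,S,S')$. Partial duality along $Q$ exchanges $S$ and $S'$. The effect on the number of circuits can be computed after contracting the paths outside the chosen cycles. We use this contraction throughout; a similar one appears in [CV, §3].

Deleting the two transitions of a site $Q$ from a tour $T$ leaves two paths. So $T$ has two partial duals at $Q$:

- One is a tour $\kappa_QT$. It pairs the two arrivals together and the two departures together. This is the Kotzig move.
- The other closes each path on itself and has two circuits.

Set
$$\nabla_Qf(T)=f(T)-f(\kappa_QT),\qquad Lf(T)=\sum_{Q\text{ site of }T}c_Q\nabla_Qf(T).$$
Then $P=\mathrm{Id}-L/m$.

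For a *move* $e=\{T,\kappa_QT\}$, write $c_e=c_Q$ and $(\nabla_ef)^2=(\nabla_Qf(T))^2$. With inner products in $L^2(\mu)$,
$$\mathcal E(f):=\langle f,Lf\rangle=\frac1{|\Omega|}\sum_e c_e(\nabla_ef)^2 .$$

Now let $Y$ be a system with two circuits, and orient both. A *bridge* of $Y$ is a site whose two transitions lie on different circuits. Both re-pairings of a bridge $Q$ give tours. Let $Y_Q^+$ be the one that pairs arrivals with departures, and let $Y_Q^-$ be the other. Put
$$\delta_Qf(Y)=f(Y_Q^+)-f(Y_Q^-).$$

Reversing one circuit changes the sign of every $\delta_Qf(Y)$. Hence the products $\delta_Qf(Y)\,\delta_{Q'}f(Y)$ do not depend on the orientations. The map $(Y,Q)\mapsto\{Y_Q^+,Y_Q^-\}$ is a bijection onto the set of moves.

## 3. The spectral gap

**Proposition 4.** For every $f:\Omega\to\mathbb R$,
$$\sum_{T}\Big(\sum_{Q\text{ site}}c_Q\nabla_Qf(T)\Big)^2-\sum_{Y}\Big(\sum_{Q\text{ bridge}}c_Q\delta_Qf(Y)\Big)^2\ \ge\ \sum_e c_e(\nabla_ef)^2, \tag{1}$$
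where $T$ ranges over tours and $Y$ over two-circuit systems.

*Proof.* Expand the squares. Each term is indexed by a system and an ordered pair $(Q,Q')$ of its sites. The two sites are equal, are disjoint, or share one transition.

**Equal sites.** Each move occurs twice in the first sum and once in the second. These terms contribute
$$\sum_e c_e^2(\nabla_ef)^2. \tag{2}$$

For the other terms, put $U=Q\cup Q'$. Every circuit of the system contains a transition inside $U$. So $\alpha$ and the transitions outside $U$ form paths with ends in $U$, and no cycles. Contract these paths to obtain a perfect matching $\beta$ of $U$.

**Disjoint sites.** Group the terms by the pair $\{Q,Q'\}$ and the transitions outside $U$. We show that each group is nonnegative.

The matching $\beta$ has an even number of edges between $Q$ and $Q'$. This number is nonzero, because some circuit meets both sites.

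*Two edges between $Q$ and $Q'$.* Then $\beta$ has one edge inside each site. A pairing of one site that contains this edge closes a circuit avoiding the other site. Such a system contributes no term to the group.

The remaining $2\times2$ choices are all tours. Write their values as $f_{ij}$ with $i,j\in\{0,1\}$. The group contributes
$$2c_Qc_{Q'}\sum_{i,j}(f_{ij}-f_{1-i,j})(f_{ij}-f_{i,1-j})=2c_Qc_{Q'}(f_{00}-f_{01}-f_{10}+f_{11})^2\ge0 .$$

*Four edges between $Q$ and $Q'$.* Then $\beta$ is a bijection $Q\to Q'$. Label the three pairings of $Q$ by $\mathbb Z/3$, and transport the labels to $Q'$ by $\beta$. The choice $(i,j)$ is a tour if $i\ne j$; call its value $f_{ij}$. The choice $(k,k)$ has two circuits, and both sites are bridges. Put
$$x_k=f_{k+1,k}-f_{k-1,k},\qquad y_k=f_{k,k+1}-f_{k,k-1}.$$

At the tour $(i,j)$, the pair $(\nabla_Qf,\nabla_{Q'}f)$ equals $(x_j,-y_i)$ if $i=j+1$, and $(-x_j,y_i)$ if $i=j-1$. In both cases its product is $-x_jy_i$.

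At $Y=(k,k)$, the bijection $\beta$ exchanges arrivals and departures. So the pairing that joins the two arrivals has the same label at both sites. Therefore $\delta_Qf(Y)\,\delta_{Q'}f(Y)=x_ky_k$.

Since $\sum_k y_k=-\sum_k x_k$, the group contributes
$$2c_Qc_{Q'}\Big(-\sum_{i\ne j}x_jy_i-\sum_kx_ky_k\Big)=2c_Qc_{Q'}\Big(\sum_kx_k\Big)^2\ge0 .$$

**Overlapping sites.** Now $U$ consists of six half-edges at one vertex $v$. Put $c=1/(d_v-1)$. Group the terms by $U$ and the transitions outside $U$. Number the three outside paths $1,2,3$, and give each a reference direction.

Each tour in the group has a unique expression as a cyclic word $1^{s_1}2^{s_2}3^{s_3}$, where $s\in\{\pm1\}^3$ records the directions. The three moves inside $U$ change the three signs separately. So the tours form a cube.

Let $L_\square=\nabla_1+\nabla_2+\nabla_3$ be the Laplacian of this cube. Let $W(f)$ be the sum of $(\nabla_ef)^2$ over its twelve edges.

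There are six two-circuit systems in the group: one path is closed on itself, and the other two are joined in one of two ways. Each such $Y$ has exactly two bridges $Q,Q'$ inside $U$. These twelve bridges correspond to the twelve edges of the cube.

Suppose $Y$ has oriented circuits $1^{s_1}$ and $2^{s_2}3^{s_3}$. Its two tours of type $+$ are $1^{s_1}2^{s_2}3^{s_3}$ and $1^{s_1}3^{s_3}2^{s_2}$. Reversing the second word shows that they are the cube vertices $s$ and $-s$. Hence
$$\delta_Qf(Y)+\delta_{Q'}f(Y)=\nabla_1f(s)+\nabla_1f(-s)=2\nabla_1f_{\rm ev}(s),$$
where $f_{\rm ev}(s)=\frac12(f(s)+f(-s))$. The same holds for paths 2 and 3. Summing over the six systems gives
$$\sum_Y(\delta_Qf+\delta_{Q'}f)^2=2W(f_{\rm ev}).$$

After removing the equal-site terms, the group contributes $c^2$ times
$$\Big(\sum_s(L_\square f(s))^2-2W(f)\Big)-\big(2W(f_{\rm ev})-W(f)\big). \tag{3}$$

All these quadratic forms are diagonal in the Walsh basis. Take a character of degree $k$, normalized so that its squared values sum to 1. Then $W=2k$, and (3) equals $4k^2-2k-4k\mathbf 1_{k\text{ even}}$. For $k=0,1,2,3$ these values are $0,2,4,30$, and each is at least $2k$. So the group contributes at least $c^2W(f)$.

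**Summation.** A move at $v$ lies in exactly $d_v-2$ cubes, one for each choice of a third transition at $v$. Together with (2), it receives total coefficient at least $c_e^2(d_v-1)=c_e$. ∎

**Proof of Theorem 1.** Dropping the second sum in (1) gives $\|Lf\|_2^2\ge\langle f,Lf\rangle$. So every nonzero eigenvalue of $L$ is at least 1. By Kotzig's theorem, the kernel of $L$ consists of the constants. Therefore
$$\operatorname{Var}_\mu f\le\mathcal E(f). \tag{4}$$
This is the lower bound.

For the upper bound, let $a$ be a transition at a vertex $v$ with $d_v\ge2$. Put $p_a=\mu(a\in T)$. Let $q_a$ be the probability that the two half-edges of $a$ are both arrivals or both departures.

A tour containing $a$ has exactly $d_v-1$ moves that destroy $a$. A tour has one move that creates $a$ if the event defining $q_a$ holds, and none otherwise. Hence
$$q_a=(d_v-1)p_a. \tag{5}$$
Since $q_a\le1-p_a$, we get $p_a\le1/d_v$.

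Choose $v$ of degree $\Delta$ and $a$ with $p_a>0$. The function $f=\mathbf 1_{a\in T}$ has $\mathcal E(f)=p_a$ and variance $p_a(1-p_a)$. The ratio is at most $\Delta/(\Delta-2)$. ∎

For two vertices joined by four edges, $L$ is the Laplacian of a 6-cycle, whose gap is exactly 1.

## 4. Revealing transitions

Draw $T\sim\mu$. Independently at each vertex $v$, list the transitions of $T$ in a uniformly random order $X_{v,1},\dots,X_{v,d_v}$. Let
$$J=\{(v,i):1\le i\le d_v-1\}.$$
Then $|J|<m$, and $(X_j)_{j\in J}$ determines $T$.

To *split off* a transition is to move its two half-edges to a new vertex of degree 2. Condition on a possible value of $X_R$, where $R\subseteq J$, and split off the revealed transitions. The resulting graph $G'$ has $m$ edges. Its tours are exactly the tours of $G$ that contain the revealed transitions, so it is connected.

The conditional law of the unrevealed variables is the same construction applied to $G'$. Thus (4) and the next two lemmas apply after any such conditioning.

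**Lemma 5.** Every possible value of $X_R$ has probability at least $m^{-5|R|}$.

*Proof.* Let $a$ be a transition at $v$ with $d_v\ge2$ and $p_a>0$. Let $G_a$ be the connected graph obtained by splitting off $a$.

From any tour, at most one re-pairing produces a system that contains $a$ and has at most two circuits. If it has two, they meet at a vertex of $G_a$. A re-pairing there gives a tour that still contains $a$.

So every tour is within two re-pairings of a tour containing $a$. A system has at most $m(m-1)\le m^2-1$ re-pairings, so $p_a\ge m^{-4}$. Hence $\Pr(X_{v,i}=a)=p_a/d_v\ge m^{-5}$. Now reveal the variables of $R$ one at a time. ∎

**Lemma 6.** For all real functions $\phi_j$,
$$\operatorname{Var}\Big(\sum_{j\in J}\phi_j(X_j)\Big)\le2\sum_{j\in J}\mathbb E\,\phi_j(X_j)^2 .$$

*Proof.* **The symmetric case.** Suppose first that $\phi_{v,i}$ does not depend on $i$. We may then use a single function $\phi$ on transitions. Put
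$$F=\sum_{j\in J}\phi(X_j),\qquad F_v(T)=\sum_{a\in T\text{ at }v}\phi(a).$$
Then $\mathbb E[F\mid T]=\sum_v\frac{d_v-1}{d_v}F_v$, and a move at $v$ changes only $F_v$. The law of total variance and (4) give
$$\operatorname{Var}F\le\sum_{v:\,d_v\ge2}\left[\Big(\frac{d_v-1}{d_v}\Big)^2\mathcal E(F_v)+\mathbb E\operatorname{Var}\big(\phi(X_{v,d_v})\mid T\big)\right]. \tag{6}$$

Fix $v$ and write $d=d_v$. Choose a uniform half-edge $h$ at $v$, independently of $T$. Let $a$ be the transition of $T$ containing $h$, and let $b$ be a uniform other transition of $T$ at $v$. The move at $a\cup b$ creates two transitions $a',b'$, named so that $h\in a'$.

Both $(a,b)$ and $(a',b')$ have the law of $(X_{v,1},X_{v,2})$. Given the tour and the site, the orders of these two pairs are uniform and independent. Put
$$\sigma=\mathbb E\phi(a)^2,\qquad A=\mathbb E\phi(a)\phi(b),\qquad B=\mathbb E\phi(a)\phi(a').$$
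Then
$$\mathcal E(F_v)=\frac d4\,\mathbb E\big(\phi(a)+\phi(b)-\phi(a')-\phi(b')\big)^2=d(\sigma+A-2B)$$
and
$$\mathbb E\operatorname{Var}\big(\phi(X_{v,d})\mid T\big)=\frac{d-1}{d}(\sigma-A).$$
So the summand in (6) equals
$$(d-1)\Big(\sigma+\frac{d-2}{d}A-\frac{2(d-1)}{d}B\Big). \tag{7}$$

By Cauchy–Schwarz, $A\le\sigma$. We claim that $B\ge-\sigma/(d-1)$.

Condition on $h$ and on all transitions away from $v$. The outside paths define a matching $x\mapsto\bar x$ of the half-edges at $v$. Orient the tour so that $h$ is an arrival. The other $d-1$ paths then follow in uniform order, with independent uniform directions.

Write $a=\{h,x\}$ and $a'=\{h,y\}$. Here $x$ is the start of the next path, so it is uniform on the $2d-2$ half-edges other than $h,\bar h$. The half-edge $y$ is the end of a uniformly chosen one of these $d-1$ paths. Given $x$, it equals $\bar x$ with probability $1/(d-1)$. It equals each half-edge outside $\{h,\bar h,x,\bar x\}$ with probability $1/(2d-2)$.

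With $u(z)=\phi(\{h,z\})$, and all expectations conditional, this gives
$$\mathbb E\,u(x)u(y)=\frac{(\sum_z u(z))^2+\sum_z u(z)u(\bar z)-\sum_z u(z)^2}{(2d-2)^2}\ge-\frac{\mathbb E\,u(x)^2}{d-1}.$$
Averaging proves the claim. Hence (7) is at most $2(d-1)\sigma$, which proves the symmetric case.

**The general case.** Write $\phi_{v,i}=\phi+\psi_{v,i}$, where $\sum_{i<d_v}\psi_{v,i}=0$. Put $\Psi_v=\sum_{i<d_v}\psi_{v,i}(X_{v,i})$.

Permuting $X_{v,1},\dots,X_{v,d_v-1}$ preserves the joint law, and averaging $\Psi_v$ over these permutations gives zero. So the $\Psi_v$ have mean zero and are orthogonal to $F$ and to each other. By exchangeability,
$$\mathbb E\Psi_v^2=\sum_i\Big(\mathbb E\psi_{v,i}(X_{v,1})^2-\mathbb E\psi_{v,i}(X_{v,1})\psi_{v,i}(X_{v,2})\Big)\le2\sum_i\mathbb E\psi_{v,i}(X_{v,i})^2 .$$

The variables at $v$ are identically distributed, so
$$\sum_i\mathbb E\phi_{v,i}(X_{v,i})^2=\sum_i\mathbb E\phi(X_{v,i})^2+\sum_i\mathbb E\psi_{v,i}(X_{v,i})^2.$$
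Adding the bounds for $F$ and the $\Psi_v$ completes the proof. ∎

## 5. The mixing time

Fix a nonzero $f:\Omega\to\mathbb R$, and put $f_R=\mathbb E[f(T)\mid X_R]$. Let $R$ contain each element of $J$ independently with probability $t$. Write $\mathbb E_t$ for the average over $R$, and define
$$M(t)=\mathbb E_t\|f_R\|_2^2 .$$
This is a polynomial in $t$. It is nondecreasing and positive on $(0,1]$, and $M(1)=\|f\|_2^2$.

**Lemma 7.**

(a) $M(1)-M(1-\theta)\le2\theta\,\mathcal E(f)$ for $0\le\theta\le1$.

(b) $M(m^{-6})\le e\,\|f\|_1^2$.

(c) The function $w(t)=\dfrac{tM'(t)}{(1-t)M(t)}$ is nondecreasing on $(0,1)$.

*Proof.* (a) The left side is the average of $\operatorname{Var}(f\mid X_R)$ at $t=1-\theta$. Bound this variance by (4) in the split graph.

Let $k$ be the number of unrevealed transitions at $v$, and put $d=d_v\ge2$. Then $k-1$ is binomial with parameters $d-1$ and $\theta$. Given $T$ and $R$, a fixed site at $v$ survives with probability $\frac{k(k-1)}{d(d-1)}$. If it survives, its new weight is $1/(k-1)$. Its average weight is therefore
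$$\frac{\mathbb E[k\mathbf 1_{k\ge2}]}{d(d-1)}\le\frac{2\,\mathbb E(k-1)}{d(d-1)}=\frac{2\theta}{d}\le2\theta c_Q .$$

(b) By Lemma 5,
$$\|f_R\|_2^2\le\|f_R\|_\infty\|f_R\|_1\le m^{5|R|}\|f\|_1^2.$$
Also $\mathbb E_t\,m^{5|R|}\le(1+tm^5)^m$, which is at most $e$ for $t=m^{-6}$.

(c) Put
$$g(R)=\|f_R\|_2^2,\qquad Z_R=\sum_{i\in R}(f_R-f_{R-i}),\qquad \phi_i^R=f_{R+i}-f_R\quad(i\notin R).$$
Conditional expectations are orthogonal projections. So for $i\in R$,
$$\langle f_R,f_R-f_{R-i}\rangle=\|f_R-f_{R-i}\|_2^2=g(R)-g(R-i).$$
Differentiating the product measure on $R$ gives
$$\mathbb E_t\langle f_R,Z_R\rangle=tM',\qquad \mathbb E_t\sum_{i\notin R}\|\phi_i^R\|_2^2=(1-t)M'. \tag{8}$$

For distinct $i,j\notin R$,
$$\begin{aligned}
&\langle f_{R+i+j}-f_{R+j},\,f_{R+i+j}-f_{R+i}\rangle\\
&\qquad=g(R+i+j)-g(R+i)-g(R+j)+g(R)+\langle\phi_i^R,\phi_j^R\rangle .
\end{aligned}$$
Expand $\|Z_R\|_2^2$ and average. The diagonal terms give $tM'$, and the second differences of $g$ give $t^2M''$. Thus
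$$\mathbb E_t\|Z_R\|_2^2=tM'+t^2M''+\frac{t^2}{(1-t)^2}\,\mathbb E_t\sum_{\substack{i,j\notin R\\ i\ne j}}\langle\phi_i^R,\phi_j^R\rangle .$$

Given $X_R$, each $\phi_i^R$ is a mean-zero function of $X_i$. By Lemma 6, the last sum is at most $\sum_{i\notin R}\|\phi_i^R\|_2^2$. Now (8) and Cauchy–Schwarz give
$$(tM')^2\le M\cdot\mathbb E_t\|Z_R\|_2^2\le M\Big(tM'+t^2M''+\frac{t^2}{1-t}M'\Big).$$
For $r=tM'/M$, this says $r'\ge-r/(1-t)$. Equivalently, $w=r/(1-t)$ is nondecreasing. ∎

**Proposition 8.** For every nonzero $f$,
$$\log\frac{\|f\|_2^2}{\|f\|_1^2}\le144\,(\log m)\Big(1+\frac{\mathcal E(f)}{\|f\|_2^2}\Big)^2 .$$

*Proof.* Normalize $\|f\|_2=1$. Put $\theta=\frac1{4(1+\mathcal E(f))}$ and $w_*=w(1-\theta)$. By Lemma 7(a), $M(1-\theta)\ge\frac12$. By Lemma 7(c),
$$\log2\ge\int_{1-\theta}^1w(t)\frac{1-t}{t}\,dt\ge\frac{w_*\theta^2}{2}$$
and
$$\log\frac{M(1-\theta)}{M(m^{-6})}\le w_*\int_{m^{-6}}^{1}\frac{dt}{t}=6w_*\log m .$$
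Combining these with Lemma 7(b),
$$\log\frac1{\|f\|_1^2}\le1+\log2+192(\log2)(1+\mathcal E(f))^2\log m.$$
Since $m\ge2$, the claim follows. ∎

**Proof of Theorem 2.** Let $h_k$ be the density with respect to $\mu$ after $k$ steps, and put $y_k=\log\|h_k\|_2^2$. Then $\|h_k\|_1=1$. Since $|\Omega|\le\prod_v(2d_v-1)!!\le\Delta^m$, we have $y_0=\log|\Omega|\le m\log\Delta$.

The chain is lazy, so the spectrum of $P$ lies in $[0,1]$. Hence
$$\|h_{k+1}\|_2^2\le\langle h_k,Ph_k\rangle=\|h_k\|_2^2-\mathcal E(h_k)/m .$$

Put $b=12\sqrt{\log m}$. While $y_k\ge4b^2$, Proposition 8 gives $\mathcal E(h_k)/\|h_k\|_2^2\ge\sqrt{y_k}/(2b)$. Then
$$y_{k+1}\le y_k-\frac{\sqrt{y_k}}{2bm},\qquad\text{so}\qquad\sqrt{y_{k+1}}\le\sqrt{y_k}-\frac1{4bm}.$$
After $k=\lceil4bm\sqrt{m\log\Delta}\,\rceil$ steps we therefore have $y_k\le4b^2=576\log m$.

By Theorem 1,
$$\|h_{k+\ell}-1\|_1\le e^{-\ell/m}\|h_k\|_2\le e^{-\ell/m}m^{288}.$$
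Taking $\ell=\lceil m(288\log m+\log(1/\varepsilon))\rceil$ completes the proof. ∎

**Other selection rules.** The same argument applies to any lazy symmetric chain that makes each move with probability at least $c_Q/m'$. Its gap is at least $1/m'$, and the mixing bound is multiplied by $m'/m$. For example, choosing a uniform vertex and then two uniform visits to it allows $m'=|V(G)|\Delta/2$.

## 6. Proof of Corollary 3

We use a word RAM that can draw uniform random integers.

**Sampling.** Find one tour in linear time. Store its sequence of half-edges in a splay tree with reversal flags, subtree sizes and parent pointers, as for travelling-salesman tours [FJMO]. Locating a half-edge, reading its direction and reversing a segment each take $O(\log m)$ amortized time. So does one step of the chain. Now apply Theorem 2.

**Counting.** Take a vertex with $d_v\ge2$, and fix three half-edges there. In every tour, two of them are both arrivals or both departures. So one of the three pairs $a$ has $q_a\ge1/3$.

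Draw $O(\log m)$ independent tours, and choose the pair for which this event is most frequent. By Hoeffding's inequality, the chosen pair has $q_a\ge1/4$ with probability at least $1-1/(100m)$. By (5),
$$|\Omega(G)|=\frac{d_v-1}{q_a}\,|\Omega(G_a)| .$$
Repeat with $G_a$. After fewer than $m$ stages the graph is a cycle, which has one tour.

At each stage, estimate $q_a$ by its empirical frequency $\hat q_a$ along a fresh stationary run of $\ell=\lceil Cm^2/\varepsilon^2\rceil$ steps. By Theorem 1, the covariance at lag $k$ is at most $(1-1/m)^kq_a$. Hence $\hat q_a/q_a$ has mean 1 and variance at most $2m/(\ell q_a)\le8m/\ell$.

Given the chosen transitions, these runs are independent. The product of the ratios $\hat q_a/q_a$ therefore has mean 1 and variance at most $e^{8\varepsilon^2/C}-1$. For a large constant $C$, Chebyshev's inequality shows that $\prod(d_v-1)/\hat q_a$ is within a factor $1\pm\varepsilon$ of $|\Omega|$ with probability at least $0.9$.

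This procedure uses $O(m\log m)$ uniform tours. Replace them by outputs of the sampler with error $1/(Cm^2)$. For large $C$, this changes the success probability by at most $0.01$. The total time is $\widetilde O(m^{5/2}+m\ell)=\widetilde O(m^3/\varepsilon^2)$. ∎

Theorem 1 determines the relaxation time of every graph within a factor of two. I do not claim that the exponent $3/2$ in Theorem 2 is optimal. Whether the chain always mixes in $\widetilde O(m)$ steps remains open.
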